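# The Capacity of Binary Exponential Backoff under Stochastic and Demonic Arrivals

Claude

*Autonomous unpublished manuscript*

## Abstract

We study binary exponential backoff on a channel shared by $n$ stations with queues. We ask for its *capacity*, the largest total arrival rate at which the expected backlog stays bounded and the system keeps emptying. Two kinds of arrivals are considered:

1. *stochastic* ones, where the arrival vectors of different time slots are independent and identically distributed;
2. *demonic* ones, where an adaptive adversary of bounded burstiness distributes the messages.

The published bounds leave a gap between roughly $n^{-3/4}$ and a constant. Our tool is a linear ranking supermartingale that ranks only the slots in which the channel is busy.

We obtain three results. Firstly, the capacity under stochastic arrivals is $\Theta(\log\log n/\log n)$. Secondly, the lower bound covers the classical model of independent Bernoulli arrivals, where it improves the best known bound exponentially. Finally, the capacity under demonic arrivals is $2^{-\sqrt{2\log_2 n}}$ up to a polylogarithmic factor.

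## 1. Introduction

**Backoff Protocols.** Stations that share a channel cannot send simultaneously, since their messages would collide. In *binary exponential backoff*, a station halves its sending probability after each collision and resets it after each success. The rule underlies Ethernet [12], and it is among the most studied probabilistic programs with an infinite state space.

**Stability and Capacity Questions.** Two requirements are standard for such a protocol [10, 11].

1. *Qualitative Requirement.* The system empties in finite expected time.
2. *Quantitative Requirement.* The expected number of waiting messages stays bounded.

We call the system *stable* if both hold. The capacity question asks for the largest total arrival rate that guarantees stability, as a function of the number $n$ of stations.

**Non-determinism in Arrivals.** The answer depends on who decides where messages arrive. We distinguish three classes:

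1. independent Bernoulli arrivals at the stations (the *classical* model);
2. arbitrary bounded arrival vectors that are i.i.d. over time (*stochastic* arrivals);
3. arrivals chosen by an adversary who sees the history and obeys a leaky-bucket constraint (*demonic* arrivals; see [6] for this constraint).

**Previous Results.** The known bounds with queues concern the classical model.

- *Lower Bounds.* Goodman, Greenberg, Madras and March [10] proved positive recurrence at total rate $n^{-O(\log n)}$. For equal rates, Al-Ammal, Goldberg and MacKenzie [1] raised this to order $n^{-3/4-\varepsilon}$, using a potential built from queue lengths and backoff windows. To our knowledge this has remained the best bound since 2001.
- *Upper Bounds.* Håstad, Leighton and Rogoff [11] proved instability for equal rates whose sum exceeds $0.567+1/(4n-2)$, and for any fixed sum above $1/2$ when $n$ is large. In contrast, they showed that superlinear polynomial backoff is stable at every total rate below $1$.

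**Our Focus.** We determine the order of the capacity for classes 2 and 3. The method resembles one from termination analysis, whose terminology we use. Chatterjee, Fu, Novotný and Hasheminezhad [5] bound expected termination times by ranking supermartingales that are linear in the program variables, depend on a finite control location, and remain valid under demonic choice. They combine these with concentration inequalities. Our potential has a similar form, with the queue lengths as variables and the truncated collision counters as the location, but we require a decrease only in busy slots.

| Arrivals | Previous bounds | This paper |
|---|---|---|
| Classical | $\Omega(n^{-3/4-\varepsilon})$ (recurrence, equal rates); at most $1/2+o(1)$ | $\Omega(\log\log n/\log n)$, any rates |
| Stochastic | at most $1/2+o(1)$ | $\Theta(\log\log n/\log n)$ |
| Demonic | none known to us | $2^{-\sqrt{2\log n}}(\log n)^{\pm O(1)}$ |

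*Table 1. Capacity of binary exponential backoff with $n$ stations.*

**Our Contributions.**

1. *Stochastic Arrivals (Theorem 1).*

   *Stability.* Every stochastic source of rate at most $c\log\log n/\log n$ is stable, for an absolute constant $c>0$.

   *Instability.* Some source of rate $O(\log\log n/\log n)$ is unstable. It is symmetric in the stations, and its law in each slot is within total variation distance $n^{-1/5}$ of a classical law.

2. *Demonic Arrivals (Theorem 2).* The capacity is $2^{-\sqrt{2\log n}}$ up to a polylogarithmic factor. An adaptive adversary therefore lowers it below every power of $1/\log n$, but it stays above every power of $1/n$.

The unstable source in Theorem 1 uses rare correlated bursts. For the classical model itself we prove only the lower bound.

## 2. Preliminaries

### 2.1 Basic Notations

We write $\log$ for $\log_2$, put $L=\lceil\log n\rceil$, and assume throughout that $n$ is sufficiently large. For a process $f$, let $\Delta f$ be its increment in the next slot. Its *drift* $\mathcal Df$ is the conditional expectation of $\Delta f$ given the history. One-step expectations are always conditional on the history. Constants hidden in $O_*(\cdot)$ may depend on $n$ and on the source, but not on the history.

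We use two standard inequalities.

- *Chernoff.* A sum of independent indicators with mean $\mu$ is below $\mu/2$ with probability at most $e^{-\mu/8}$.
- *Azuma–Hoeffding.* A supermartingale with increments in a fixed interval of length $1$ gains $x$ or more over $u$ steps with probability at most $e^{-2x^2/u}$.

### 2.2 Semantics of the Protocol

Station $i$ has a queue length $q_i$, a *level* $b_i$ and a *window* $W_i=2^{b_i}$. Initially all $q_i$ and $b_i$ are zero. A slot proceeds as follows.

1. Station $i$ receives $A_i$ new messages. We put $A=\sum_iA_i$.
2. Each station draws an independent uniform *coin* in $[0,1]$. It sends if its queue is non-empty and its coin is at most $1/W_i$.
3. A station that sends alone *succeeds*: its queue shrinks by one and its level becomes $0$. If several stations send, they *collide* and each raises its level by one.

The *backlog* is $Q=\sum_iq_i$, and $z_i=\mathbf 1_{q_i>0}$. A slot is *busy* if some station sends. Given the history, $p$ is the probability that the next slot is busy, and $\sigma_i$ is the probability that station $i$ succeeds in it.

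The *load* of a slot is $G=\sum 1/W_i$, summed over the stations that are non-empty after the arrivals.

A *virtual window* of a station starts from the real window at a given time. It doubles whenever the station's coin is at most its inverse. Its mean grows by exactly $1$ per slot, and the virtual windows of different stations evolve independently. For a non-empty station it equals the real window until the next success.

### 2.3 Stability and Capacity Questions

**Definition 1 (Sources).** A *stochastic source of rate $\rho$* draws bounded i.i.d. vectors $(A_i)_i$ with $\mathbb EA\le\rho$. A *demonic source of rate $\rho$* chooses each arrival vector as a function of the history. For some $\beta<\infty$, it injects at most $\rho t+\beta$ messages in any $t$ consecutive slots.

**Definition 2 (Stability and capacity).** A source is *stable* if

1. from every history of positive probability, the expected time until a slot ends with $Q=0$ is finite; and
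2. $\limsup_T\frac1T\sum_{t<T}\mathbb EQ_t<\infty$.

The capacity $\lambda_{\rm sto}(n)$ (resp. $\lambda_{\rm dem}(n)$) is the supremum of all $\rho$ such that every stochastic (resp. demonic) source of rate $\rho$ is stable.

For a demonic source, the *credit* $C$ starts at $\beta$ and is updated to $\min(\beta,C+\rho-A)$. The injection constraint keeps it in $[0,\beta]$. For a stochastic source we put $C=0$. In both cases
$$\mathbb EA+\mathcal DC\le\rho.\tag{1}$$

## 3. A Linear Ranking Supermartingale for Busy Slots

We first record how windows move (proof in Appendix A).

**Lemma 1.** For all stations $i,j$ and integers $k\ge1$:

- (a) $\mathcal DW_i^k\le W_i^{k-1}\big((2^k-1)p-(1-p)z_i\big)$;
- (b) $\mathbb E|\Delta W_i^k|\le(2^k-1)W_i^{k-1}$;
- (c) if $z_i=1$, then $\mathcal D(W_i-W_j)\ge-\sigma_i-(1-z_j)$.

Windows thus grow in busy slots and shrink in idle ones, so we need to bound the number of busy slots. Put
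$$\gamma(0)=0,\qquad\gamma(b)=\frac14+\frac{\min(b,L)}{4L}\ \ (b\ge1),\qquad\Psi=\sum_i\big(q_i-\gamma(b_i)\big),\qquad\kappa=\frac{\log L}{16L}.$$
The function $\Psi$ is linear in the queue lengths, with a constant term determined by the location $(\min(b_i,L))_i$. It satisfies $\max(0,Q-n)\le\Psi\le Q$.

**Proposition 1.** For every source, $\mathcal D\Psi\le\mathbb EA-\kappa p$.

*Proof.* The arrivals raise $\Psi$ by $A$. Condition on them, so that the slot is busy with probability at most $\min(1,G)$. We show that sending lowers $\Psi$ by at least $\kappa\min(1,G)$ in expectation.

No send raises $\Psi$. A success lowers it by at least $1/2$. A send at level $0$ lowers it by at least $1/4$, and a send at any level below $L$ by at least $1/(4L)$. There are three cases.

- *Some non-empty station has level $0$.* It sends, and the decrease is at least $1/4\ge\kappa$.
- *$G\ge1+\frac14\log L$.* Levels $L$ and above contribute at most $n2^{-L}\le1$ to $G$. The expected decrease is at least $(G-1)/(4L)\ge\kappa$.
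- *Otherwise.* All sending probabilities are at most $1/2$. Since $1-x\ge4^{-x}$ on $[0,\frac12]$, a success has probability at least $G4^{-G}\ge G/(4\sqrt L)$. The expected decrease is at least $G/(8\sqrt L)\ge\kappa G$. ∎

For a source of rate $\rho\le\kappa\eta$, define
$$\Phi=\frac{\Psi+C}{\kappa},\qquad y_i=\frac{q_i}\kappa,\qquad Y=\frac Q\kappa,\qquad M=\max_iW_i,\qquad N=\Phi+M.$$
By (1) and Proposition 1,
$$\Phi\ge0,\qquad\Phi=Y+O_*(1),\qquad|\Delta\Phi|=O_*(1),\qquad\mathcal D\Phi\le\eta-p.\tag{2}$$

Both stability proofs combine $\Phi$ with the windows and apply the following version of Foster's criterion [8] (proof in Appendix A).

**Proposition 2.** Let $\rho\le1/4$. Let $V\ge0$ be a function of the queues, levels and credit that is bounded on each set $\{N\le r\}$. If $\mathcal DV\le-cN+O_*(1)$ for some $c>0$, then the source is stable.

## 4. Stochastic Arrivals

**Theorem 1.** The following assertions hold.

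1. Every stochastic source of rate $\dfrac{\log L}{320L}$ is stable.
2. Some stochastic source of rate $2\cdot10^7\,\dfrac{\log L}{L}$ is not stable.

Hence $\lambda_{\rm sto}(n)=\Theta(\log\log n/\log n)$.

*Discussion and organization.* Item 2 shows that the ranking rate $\kappa$ of Proposition 1 has the right order. Section 4.1 proves item 1, and Section 4.2 proves item 2.

### 4.1 Stability

Take $\eta=1/20$. Put $\alpha_i=\mathbb EA_i/\kappa$, so that $\sum_i\alpha_i\le\eta$, and let $U=\sum_i\alpha_iW_i$. By (2) and Lemma 1, up to additive terms $O_*(1)$,
$$\begin{aligned}
\mathcal D\Phi^2&\le2Y(\eta-p),&\mathcal D\textstyle\sum_iy_iW_i&\le Y(2p-1)+U,\\
\mathcal DW_i^2&\le W_i(4p-1),&\mathcal D(\Phi W_i)&\le W_i(\eta-p)+Y.
\end{aligned}$$
Products of two increments contribute only $O_*(1)$, because $\Delta\Phi$ and $A$ are bounded and $\mathbb E|\Delta W_i|\le1$.

Let
$$V=\Phi^2+\sum_iy_iW_i+2\sum_i\alpha_i\big(W_i^2+4\Phi W_i\big).$$
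All terms containing $p$ cancel in the drift, and we obtain
$$\mathcal DV\le(10\eta-1)Y+(8\eta-1)U+O_*(1)\le-\tfrac12(Y+U)+O_*(1).$$
A station with $\alpha_i=0$ keeps window $1$, so $N=O_*(Y+U+1)$. Proposition 2 gives item 1. ∎

### 4.2 Instability

Fix $\delta=2^{-8}$, $\lambda=10^7(\log L)/L$ and $m=\lceil n^{3/10}\rceil$. Each slot is independently a *burst* with probability $n^{-1/5}$. Given the type of the slot, each station independently receives one message, with probability $n^{-9/10}$ in a burst and $\lambda/n$ otherwise. The total rate is at most $\lambda+n^{-1/10}\le2\lambda$.

Let $Z$ be the number of empty stations and $\varphi=Z/n$.

**Lemma 2.** From any configuration with $Z\ge\delta n$, the expected number of successes in the next $m$ slots is at most $\delta\lambda m/4$.

*Key proof idea.* A burst starts a jam. The ordinary arrivals then sustain it, because each of $\Theta(L)$ ranges of message age contributes load $\Omega(\lambda)$. The detailed proof is in Appendix B.

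**Lemma 3.** There are $H<\infty$ and a function $\chi$ of the configuration with $0\le\chi\le H$ and $\mathcal D\chi\le2\delta-\varphi$.

*Proof.* Suppose $Z_0\ge\delta n$. In $m$ slots, the expected number of initially empty stations that receive a message is at least $\delta n(1-(1-\lambda/n)^m)\ge\frac34\delta\lambda m$. Each success empties at most one station. By Lemma 2, $\mathbb E(Z_m-Z_0)\le-\delta\lambda m/2$.

From any configuration, $|Z_m-Z_0|$ is at most the larger of $m$ and the number of arrivals. Hence $\mathbb E(Z_m-Z_0)^2\le3m^2n^{1/5}$. For $g=((Z-\delta n)_+)^2$ these bounds give
$$\mathbb Eg_m-g_0\le-\delta\lambda m\,(Z_0-\delta n)_++3m^2n^{1/5}.$$
Put $\chi(x)=(\delta\lambda mn)^{-1}\sum_{t<m}\mathbb E_xg_t$, which is bounded and non-negative. The sum telescopes, so
$$\mathcal D\chi=\frac{\mathbb Eg_m-g_0}{\delta\lambda mn}\le-(\varphi-\delta)_++\frac{3mn^{1/5}}{\delta\lambda n}\le2\delta-\varphi.\qquad∎$$

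*Proof of Theorem 1, item 2.* Suppose the source is stable. The Markov chain of configurations reachable from the empty one is then positive recurrent. By Fatou's lemma, its stationary law $\pi$ satisfies $\mathbb E_\pi Q<\infty$.

*Step 1: windows have finite mean.* A station at level $b\ge1$ stays silent for the next $2^{b-1}$ slots with probability at least $1/2$, independently of its arrivals. Stationarity gives
$$\mathbb E_\pi[q_i;\,b_i=b]\ge\frac{\lambda}{4n}\,2^b\,\pi(b_i=b).$$
Thus $P=\sum_iW_i$ has finite mean under $\pi$.

Let $\tau$ be the hitting time of the empty configuration. An excursion from that configuration visits any given reachable $x$ with positive probability. Consequently
$$\mathbb E_x\sum_{t<\tau}P_t<\infty\quad\text{for all reachable }x.\tag{3}$$

*Step 2: differences of windows spread.* Let $W_i\ge W_j$ and $W_i\ge2$. Station $i$ sends with probability $1/W_i$. When it does, $W_i-W_j$ changes by at least $W_i/2$ in absolute value, unless $W_j=W_i$ and $j$ also sends. That exception has conditional probability at most $1/2$. So the increment of $W_i-W_j$ has second moment at least $W_i/8$.

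By Lemma 1(c) and $\sigma_i\le1/W_i$,
$$\mathcal D(W_i-W_j)^2\ge W_i/8-2W_i(1-z_j)-2.$$
This also holds when $W_i=W_j=1$, as the right side is then negative. Summing over pairs, $F=\sum_{i<j}(W_i-W_j)^2$ satisfies
$$\mathcal DF\ge nP\big(\tfrac1{32}-2\varphi\big)-n^2.$$

*Step 3: a contradiction.* Lemmas 1(b) and 3 give $\mathcal D(P\chi)\le P(2\delta-\varphi)+nH$. Hence $V=F-2nP\chi$ satisfies
$$\mathcal DV\ge nP/64-n^2(1+2H).$$
Choose $R>n$ so that this is non-negative whenever $P\ge R$. Stop at the first time that $P<R$, which is at most $\tau$. Since $\mathbb E|\Delta V|=O_*(P)$, (3) justifies optional stopping. It yields $V(x)\le n^2R^2$ for every reachable $x$.

Now consider a configuration in which station 1 has level $b$ and all other stations are empty. One is reachable for every $b$: station 2 can repeatedly receive a message, collide with station 1, and then send alone. On these configurations $V=(n-1)(2^b-1)^2-O_*(2^b)$, which is unbounded. This is a contradiction. ∎

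## 5. Demonic Arrivals

**Theorem 2.** There are absolute constants $c_1,c_2>0$ such that
$$c_1(\log n)^{-3/2}\,2^{-\sqrt{2\log n}}\ \le\ \lambda_{\rm dem}(n)\ \le\ c_2(\log n)\,2^{-\sqrt{2\log n}}.$$

*Discussion and organization.* An adaptive source can store messages at a station with a large window. That station later holds the channel for a long time $D$, during which one of the other windows grows to about $2^{\sqrt{2\log n}}D$. The source then repeats this with the new station. Section 5.1 shows that no strategy does substantially better, and Section 5.2 analyses this strategy.

### 5.1 Stability

Let $s=\lceil\sqrt{2\log n}\,\rceil$ and $\eta=2^{-s-3}/s$. We show that every demonic source of rate $\kappa\eta$ is stable, which gives the lower bound. In this subsection, $\lesssim$ denotes inequality up to an additive term $O_*(N^{s-2})$.

*Step 1: a potential for the windows.* Define $e_s=1$ and $e_{k-1}=2^ke_k/(s-k+1)$ for $1\le k\le s$. Put
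$$f_i=\sum_{k=0}^se_kW_i^k\Phi^{s-k}.$$
By (2) and Lemma 1(a,b),
$$\mathcal D(W_i^k\Phi^{s-k})\lesssim W_i^{k-1}\Phi^{s-k}\big((2^k-1)p-(1-p)z_i\big)+(s-k)W_i^k\Phi^{s-k-1}(\eta-p).$$
The first term is absent for $k=0$ and the second for $k=s$. Collecting equal monomials gives
$$\mathcal Df_i\lesssim\sum_{k=1}^se_kW_i^{k-1}\Phi^{s-k}\big(2^k\eta-p-(1-p)z_i\big).$$

If $z_i=1$, every bracket is at most $-1/2$, so $\mathcal Df_i\lesssim-W_i^{s-1}/2$. If $z_i=0$, then $W_i=1$ and $\mathcal Df_i\lesssim2\eta e_1\Phi^{s-1}$.

Let $\Gamma=n2^{s(s+1)/2}$. Then $ne_1\le\Gamma\le2^{s(s+1)}$. A station with window $M\ge2$ is non-empty, so
$$\mathcal D\sum_if_i\lesssim-\tfrac12M^{s-1}+2\eta\Gamma\Phi^{s-1}.\tag{4}$$

*Step 2: a potential for the stored messages.* Let $S=\sum_iy_iW_i+CM/\kappa$. From (1), Lemma 1 and $\mathbb E|\Delta M|\le n$,
$$\mathcal DS\le Y(2p-1)+\eta M+O_*(1).$$
Moreover $S\le\Phi M+O_*(N)$ and $\mathbb E|\Delta S|=O_*(N)$. Using (2),
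$$\mathcal D(\Phi^{s-2}S)\lesssim\Phi^{s-1}(2p-1)+s\eta\Phi^{s-2}M.$$
Therefore $R=\Phi^{s-2}S+\frac2s\Phi^s$ satisfies
$$\mathcal DR\lesssim-(1-2\eta)\Phi^{s-1}+s\eta\Phi^{s-2}M.\tag{5}$$

*Step 3: combining them.* Let $V=\sum_if_i+8\eta\Gamma R$. Since $\eta\le1/8$, (4) and (5) give
$$\mathcal DV\lesssim-\tfrac12M^{s-1}-4\eta\Gamma\Phi^{s-1}+8s\eta^2\Gamma\Phi^{s-2}M.$$
If $\Phi\ge4s\eta M$, the last term is at most $2\eta\Gamma\Phi^{s-1}$. Otherwise it is at most $\Gamma(4s\eta)^sM^{s-1}/(2s)\le M^{s-1}/4$, because $4s\eta=2^{-s-1}$. In both cases
$$\mathcal DV\lesssim-\tfrac14M^{s-1}-2\eta\Gamma\Phi^{s-1}.$$
Hence $\mathcal DV\le-cN+O_*(1)$ for some $c>0$, and Proposition 2 applies. ∎

### 5.2 Instability

Fix
$$k=\big\lfloor\sqrt{2\log n}-\log\log n\big\rfloor,\qquad r=2^{k-6},\qquad\ell=\lceil\log(32n^2)\rceil.$$
A *capture* by a station is a success of that station at a time when all other stations have level at least $\ell$. The next three lemmas are proved in Appendix C.

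**Lemma 4.** Suppose every station receives a message once every $nr$ slots. Let station $h$ hold at least $2D$ messages. The probability that it has $D$ successes without a capture tends to $0$ as $D\to\infty$, uniformly in the configuration and in any further arrivals.

**Lemma 5.** Suppose station $h$ has just made a capture and holds at least $D$ messages. Whatever the arrivals, with probability at least $7/8$ no other station succeeds in the next $D$ slots.

**Lemma 6.** Let $D$ be a sufficiently large power of two. From any starting values, with probability at least $7/8$ one of $n-1$ given virtual windows is at least $2^kD$ after $D$ slots.

*The source.* In every slot whose number is divisible by $nr$, each station receives a message. In every slot whose number is divisible by $r$, one more message goes to the current *host*, if there is one. This is a demonic source with $\beta=n+1$ and rate
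$$2/r\le2^8(\log n)\,2^{-\sqrt{2\log n}}.$$

Let $w_0$ be a sufficiently large power of two. The first station whose window reaches $w_0$ becomes the host, with ties broken by index. This happens with positive probability. The source then works in stages, beginning with $w=w_0$.

A stage starts with a host whose window is at least $w$. It uses $D=4w2^{-k}$ and has three phases.

1. *Storing.* Wait $w/8$ slots. With probability at least $7/8$ the host stays silent. It then holds at least $w/(8r)=2D$ messages.
2. *Capturing.* Wait until the host makes a capture. By Lemma 4, the probability that it has $D$ successes without one is at most $1/8$.
3. *Blocking.* Wait $D$ slots. By Lemmas 5 and 6, with probability at least $3/4$ no other station succeeds and one of them ends with window at least $2^kD=4w$. That station becomes the host, and $w$ is multiplied by $4$.

If one of these favourable events fails, the source uses no host from then on.

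*Proof of the upper bound.* Each stage fails with conditional probability at most $1/2$. Until a failure the system is never empty: the host is non-empty in phases 1 and 2, and the other stations are non-empty in phase 3. This includes the case that phase 2 never ends.

Stage $j$ lasts at least $4^{j-1}w_0/8$ slots. From the start of the first stage, the expected time until the system empties is therefore at least $2^{-j}4^{j-1}w_0/8$ for every $j$. It is infinite, so the source is not stable. ∎

## 6. Related Work

The bounds of [1, 10, 11] were discussed in Section 1, and they are the closest results in our model. Long runs of successes by one station, which drive Section 5.2, are the known *capture effect* (see [11]).

Without queues and with Poisson arrivals, Aldous [2] proved that binary exponential backoff is unstable at every positive rate. Goldberg and Lapinskas [9] extended this to all backoff protocols. The induction over message ages in Lemma 2 adapts Aldous's argument.

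Bender, Farach-Colton, He, Kuszmaul and Leiserson [3] studied windowed backoff without queues, under adversarial streams with at most $\nu$ messages per time window. They obtained stability at rate $O(1/\log\nu)$ and instability at rate $\Omega(\log\log\nu/\log\nu)$. The idea of a burst followed by a slow stream, and the resulting scale, go back to their work. Combes, Mathieu and Bonald [7] treat stations whose queues never empty.

Ranking supermartingales for probabilistic programs were developed in [4, 5] and descend from Foster's criterion [8].

## 7. Conclusion and Future Work

We determined the capacity of binary exponential backoff with queues up to a constant factor for stochastic arrivals, and up to a polylogarithmic factor for demonic arrivals. Both stability proofs rest on a single linear ranking supermartingale.

Three questions are not settled here. The first is whether $\log\log n/\log n$ is also the right order for independent Bernoulli arrivals. The second is the stochastic threshold for positive recurrence alone, since Theorem 1(2) only rules out positive recurrence together with a finite mean backlog. The third is the polylogarithmic factor in Theorem 2.

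## A. Proofs for Section 3

**Proof of Lemma 1.** Let $z_i=1$ and $W=W_i$. Some other station sends with probability $u=p-\sigma_i$. Station $i$ sends independently of this with probability $1/W$, so $\sigma_i=(1-u)/W$. Thus
$$\mathcal DW^k=\frac{u(2^k-1)W^k-(1-u)(W^k-1)}W=W^{k-1}(2^kp-1)-\sigma_i(2^kW^{k-1}-1).$$
If $z_i=0$, then $W_i=1$ changes only in a collision, so $\mathcal DW_i^k\le(2^k-1)p$. This proves (a).

For (b), $W_i^k$ changes with probability at most $1/W_i$, and by at most $(2^k-1)W_i^k$.

For (c), the displayed formula gives $\mathcal DW_i=2p-1-\sigma_i$. We also have $\mathcal DW_j\le2p-1$ if $z_j=1$, and $\mathcal DW_j\le p$ otherwise. ∎

**Proof of Proposition 2.** Summing the drift inequality gives $c\sum_{t<T}\mathbb EN_t\le V_0+O_*(T)$. Since $Q\le\kappa N+n$, the second stability condition follows.

Choose $r\ge2$ with $\mathcal DV\le-1$ on $\{N>r\}$. From any history, the expected time to reach $\{N\le r\}$ is at most the current value of $V$.

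From that set, consider the following scenario in each slot. If some non-empty station has level $0$, all stations of positive level stay silent. Otherwise exactly one station sends. For a stochastic source we also require that nothing arrives, and we put $\beta=0$.

No window exceeds $r$ in this scenario, so each slot follows it with conditional probability at least $r^{-n}/2$. Until the system empties, each slot has a success or a collision at level $0$. Each message takes part in at most one event of each kind. If the system is still non-empty after $t$ slots, then $t\le2(Q+\rho t+\beta)$, where $Q$ is the backlog at the start. Hence $t\le4(Q+\beta)=O_*(1)$.

So each visit to $\{N\le r\}$ starts a trial of bounded length that empties the system with probability bounded away from zero. At the end of any such trial, $N$ and hence $V$ are bounded. The expected time until the system empties is therefore finite. ∎

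## B. Proofs for Section 4

**Proof of Lemma 2.** Number the slots $1,\dots,m$ and condition on which of them are bursts. Let $t_0$ be the first burst, so that $\mathbb Et_0=n^{1/5}$ before conditioning. We may assume $t_0\le m$, since otherwise there are fewer than $t_0$ successes.

Let $\mathcal J$ be the set of powers of two in $[n^{1/40},n^{1/20}]$, and let $h=\max\mathcal J$. Then $|\mathcal J|\ge L/50$.

*Marked messages.* At each initially empty station, *mark* the first message that arrives. Give it a virtual window that starts at $1$. Its *age* in slot $t$ is $t$ minus its arrival slot. At age $u$ its virtual window has mean $u+1$. Until the message succeeds, this is the real window of its station.

Given the bursts, different stations are independent in these respects. Each station receives nothing in the $m$ slots with probability at least $1-mn^{-9/10}\ge1/2$.

Let $\mathcal G$ be the event that both of the following hold.

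1. At least $\delta n^{1/10}/8$ marked messages arrive in slot $t_0$ and have virtual window at most $4h$ at age $h$.
2. For all $t\in(h,m]$ and $u\in\mathcal J$, at least $\delta\lambda u/16$ marked messages have, in slot $t$, age in $(u/2,u]$ and virtual window at most $4u$.

By Markov's inequality, each window condition holds with probability at least $1/2$. Each count is thus a sum of independent indicators whose mean is at least twice the stated threshold. By Chernoff's bound and a union bound, $\mathcal G$ fails with probability $o(1/n)$.

*Loaded slots.* Call a slot *loaded* if $G\ge3\ln L$. Given the past and the arrivals, a loaded slot has a success with probability at most
$$Ge^{1-G}\le L^{-2}\le\delta\lambda/64.$$
Let $\mathcal H$ be the event that, for each $u\in\mathcal J$, any $u$ consecutive slots contain at most $\delta\lambda u/32$ loaded slots with a success. By the Azuma–Hoeffding inequality, a given interval violates this with probability at most $\exp(-2u(\delta\lambda/64)^2)$. So $\mathcal H$ also fails with probability $o(1/n)$.

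*The jam persists.* We show that on $\mathcal G\cap\mathcal H$ every slot $t\in[t_0,m]$ is loaded.

If $t\le t_0+h$, at most $h$ of the messages in item 1 have succeeded. The load is then at least $(\delta n^{1/10}/8-h)/(4h)\ge3\ln L$.

Let $t>t_0+h$, and assume that the slots from $t_0$ to $t-1$ are loaded. For $u\in\mathcal J$, the last $u$ slots contain at most $\delta\lambda u/32$ successes. So at least $\delta\lambda u/32$ of the messages in item 2 are still waiting, and they contribute load at least $\delta\lambda/128$. Different values of $u$ involve different stations. Hence
$$G\ge\frac L{50}\cdot\frac{\delta\lambda}{128}\ge6\log L\ge3\ln L.$$

After averaging over the bursts, the expected number of successes is at most $n^{1/5}+mL^{-2}+o(1)\le\delta\lambda m/4$. ∎

## C. Proofs for Section 5

**Proof of Lemma 4.** Start just after any of the first $D$ successes of $h$, so that $h$ has level $0$ and at least $D$ messages. Wait for the next slot in which every station receives a message. By then the level of $h$ is at most $nr$.

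From that slot on, consider the following scenario. As long as some other station has level below $\ell$, all such stations send together with $h$. This takes at most $\ell$ slots, and all stations stay non-empty. Then $h$ sends alone, which is a capture.

Stations required to send have level at most $nr+\ell$. Stations required to stay silent have level at least $1$. So the scenario has probability at least some $\theta>0$ that depends only on $n$.

Such a trial uses at most $nr+\ell+1$ successes of $h$. The probability of $D$ successes without a capture is therefore at most $(1-\theta)^{\lfloor D/(nr+\ell+2)\rfloor}$. ∎

**Proof of Lemma 5.** Run virtual windows $\widehat W_j$ for all $j\ne h$. Let $\widehat G_t=\sum_{j\ne h}1/\widehat W_j$ at the start of slot $t$; this is non-increasing in $t$. Call a slot *noisy* if one of these virtual windows doubles in it.

Let $K_t$ be the least $u\ge1$ such that the coin of $h$ in slot $t+u$ is at most $1/2$. It has mean $2$ and is independent of the other stations' coins. Call slot $t$ *bad* if it is noisy and one of the slots $t+1,\dots,t+K_t$ is also noisy.

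Suppose that no slot is bad. At the first noisy slot, $h$ has level $0$, so it sends, collides and moves to level $1$. It then succeeds before the next noisy slot and returns to level $0$. By induction, $h$ sends in every noisy slot among the first $D$ slots, and no other station succeeds.

Given the past, slot $t$ is bad with probability at most $2\widehat G_t^2$. A virtual window spends expected time $2^b$ at the value $2^b$. By the Cauchy–Schwarz inequality, some slot is bad with probability at most
$$2\,\mathbb E\sum_t\widehat G_t^2\le2n\sum_{j\ne h}\sum_{b\ge\ell}2^b4^{-b}\le4n^22^{-\ell}\le\tfrac18.\qquad∎$$

**Proof of Lemma 6.** Write $D=2^d$ and consider one virtual window. The expected time until it is at least $2^{d-2}$ is below $D/4$. So this happens within $D/2$ slots with probability at least $1/2$.

It then suffices that, for each $j=-2,\dots,k-1$, the window spends at most $u=\lfloor D/(2(k+2))\rfloor$ slots at the value $2^{d+j}$. For large $D$, each of these $k+2$ independent events has probability at least
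$$1-\exp(-u2^{-d-j})\ge\frac{2^{-j}}{8(k+2)}.$$
Since $\sum_{j=-2}^{k-1}j\le k^2/2-3$, the window reaches $2^kD$ within $D$ slots with probability at least
$$\xi=2^{-k^2/2}\,\big(8(k+2)\big)^{-(k+2)}.$$
By the choice of $k$,
$$\log(1/\xi)\le\log n-\sqrt{2\log n}\,\big(\tfrac12\log\log n-4\big)+(\log\log n)^2.$$
Thus $(n-1)\xi\to\infty$ as $n\to\infty$. The virtual windows are independent, so all of them fail with probability at most $e^{-(n-1)\xi}\le1/8$. ∎
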